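\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The slope of the moduli space of cubic fourfolds]{The slope and the effective cone of the moduli space of cubic fourfolds}
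\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of cubic fourfolds with simple singularities has slope $16/9$, and that the discriminant is the only prime divisor of this slope. The previous lower bound, due to Barros, He and Kiefer, was approximately $0.0025$. It follows that the pseudoeffective cone of the period space is spanned by the Hassett divisors $\cC_2$ and $\cC_6$, so it equals the Noether--Lefschetz cone. The proof compares the multiplicities of a modular form along root strata with the valence formulas of two compact Shimura curves.
\end{abstract}

\maketitle

\section{Introduction}

An orthogonal modular variety carries infinitely many distinguished effective divisors, the \emph{Noether--Lefschetz} (NL) \emph{divisors}. On the period spaces of K3 surfaces and of cubic fourfolds their classes span the rational Picard group \cite{BLMM17}, and they generate a polyhedral cone \cite{BM19} whose rays can be computed \cite{BBFW25}. Peterson \cite{Pet15} asked, in the K3 case, whether this cone contains every effective class; see \cite{BM19,BFZ25} for the general question. For cubic fourfolds, Barros, He and Kiefer \cite{BHK26} encoded the effective cone in a single number, the slope, and bounded it from both sides. This leaves two questions, which we answer here:
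\begin{enumerate}
\item What is the exact value of the slope?
\item Which divisors attain it?
\end{enumerate}

\subsection{The slope}
Let $\cM$ be the moduli space of cubic fourfolds with at worst simple singularities. By work of Voisin, Looijenga and Laza \cite{Voi86,Loo09,Laz10}, the period map identifies $\cM$ with the complement of the Hassett divisor $\cC_2$ in a $20$-dimensional arithmetic quotient $\cD/\Gamma$. The closure of the locus of singular cubics is the Hassett divisor $\cC_6$, see \cite{Has00}. The Hodge class $\lambda$ and $\cC_2$ form a basis of ${\rm Pic}_\Q(\cD/\Gamma)$, and with the normalizations of \cite[Section 4]{BHK26}, recalled in Section \ref{sec:period},
\begin{equation}\label{eq:C6}
\cC_6=96\lambda-54\,\cC_2 .
\end{equation}

Let $E$ be an effective divisor on $\cM$ whose closure in $\cD/\Gamma$ has class $\alpha\lambda-\beta\cC_2$. Its \emph{slope} $s(E)$ is $\alpha/\beta$ if $\alpha,\beta>0$, and $\infty$ otherwise. The slope $s(\cM)$ is the infimum of these numbers. Theorem 1.1 of \cite{BHK26} states that
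\[
\frac{523777}{206215591}\leq s(\cM)\leq\frac{16}{9},
\]
where the upper bound is the slope of $\cC_6$. We close this gap.

\begin{theorem}\label{thm:slope}
The moduli space of cubic fourfolds has slope
\[
s(\cM)=\frac{16}{9}.
\]
Every effective divisor on $\cM$ of slope $16/9$ is a multiple of the divisor of singular cubics.
\end{theorem}

The inequality $s(E)\geq 16/9$ was known for divisors $E$ supported on NL divisors, because the NL cone is spanned by $\cC_2$ and $\cC_6$, see \cite{BBFW25}. Theorem \ref{thm:slope} shows that no other divisor enlarges this cone.

\begin{corollary}\label{cor:cone}
The pseudoeffective cone of the period space of cubic fourfolds is
\[
\overline{\rm Eff}(\cD/\Gamma)=\R_{\geq0}\,\cC_2+\R_{\geq0}\,\cC_6 ,
\]
so it coincides with the NL cone. Moreover, all multiples of $\cC_6$ are rigid: every regular function on $(\cD/\Gamma)\setminus\cC_6$ is constant.
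\end{corollary}

Barros, Flapan and Zuffetti \cite{BFZ25} proved the equality of the two cones for a four-dimensional period space of generalized Kummer fourfolds. Their criterion for extremality applies to NL divisors $P$ with $P^2\cdot\lambda^{n-2}<0$, where $n$ is the dimension. For $\cC_6$ this number is positive.

\subsection{Vanishing orders of modular forms}
Let $\cH_2,\cH_6\subset\cD$ be the hyperplane arrangements lying over $\cC_2,\cC_6$. Relation \eqref{eq:C6} comes from a Borcherds product $\Phi$ of weight $48$ with divisor $\cH_6+27\cH_2$, see \cite[Proposition 6.6]{Laz10}. Both results above follow from an extremal property of this form.

\begin{theorem}\label{thm:forms}
Let $F$ be a non-zero holomorphic modular form of weight $k$ for $\Gamma$, with a character of finite order, that vanishes to order at least $\beta\geq0$ along $\cH_2$. Then
\[
9k\geq16\beta .
\]
If equality holds, then $F$ is a constant multiple of a power of $\Phi$.
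\end{theorem}

\subsection{Comments on the proofs}
The lower bound in \cite{BHK26} is obtained from a family of curves that covers $\cC_6$. We use instead two individual Shimura curves, attached to root sublattices of types $A_{18}\oplus A_1$ and $A_{19}$. Both lie on the surface cut out by a sublattice $A_{18}$.

The form $F$ may vanish on this surface, say with multiplicity $171u$, where $171$ is the number of positive roots of $A_{18}$. We therefore restrict a leading Taylor coefficient of $F$, which raises the weight by $171u$. In return, the Weyl group symmetry forces this coefficient to vanish to high order wherever $A_{18}$ grows to $A_{19}$, $D_{19}$ or $A_{20}$ (Section \ref{sec:mult}). Counting zeros at CM points on the two curves (Section \ref{sec:curves}) then gives
\begin{equation}\label{eq:two}
4k\geq7\beta+3u\qquad\text{and}\qquad k+6u\geq2\beta,
\end{equation}
and eliminating $u$ yields $9k\geq16\beta$.

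The tools are classical. Leading Taylor coefficients are the quasi-pullbacks of \cite{Bor95,BKPSB98}, see also \cite{GHS13}, and the numbers of CM points are given by Eichler's formula. Restriction to modular curves was used by Poor and Yuen \cite{PY02} to constrain Siegel modular forms, and the description of intersections of special curves on a Hilbert modular surface by class numbers goes back to Hirzebruch and Zagier \cite{HZ76}.

\section{Preliminaries}

\subsection{The period space}\label{sec:period}
We write $x^2=\langle x,x\rangle$ and take root lattices to be positive definite, which is opposite to the sign convention of \cite{BHK26}. The primitive cohomology of a smooth cubic fourfold is then the lattice
\[
\Lambda=U^{\oplus2}\oplus E_8^{\oplus2}\oplus A_2
\]
of signature $(20,2)$. The domain $\cD$ is a component of $\{[z]\in\mathbb P(\Lambda_\CC)\mid z^2=0,\ \langle z,\bar z\rangle<0\}$, and $\Gamma$ consists of the isometries of $\Lambda$ that preserve $\cD$ and act trivially on $\Lambda^\vee/\Lambda\cong\Z/3\Z$. For $v\in\Lambda^\vee$ one has
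\begin{equation}\label{eq:norms}
v^2\in2\Z\ \text{ if }v\in\Lambda,\qquad v^2\in\tfrac23+2\Z\ \text{ if }v\notin\Lambda .
\end{equation}

A \emph{root} is a vector $r\in\Lambda$ with $r^2=2$, and a \emph{short vector} is a vector $v\in\Lambda^\vee$ with $v^2=2/3$. Reflections in roots belong to $\Gamma$. The reduced divisors $\cH_6$ and $\cH_2$ are the unions of the hyperplanes orthogonal to roots and to short vectors, respectively. As in \cite{BHK26}, the symbols $\cC_6$ and $\cC_2$ denote the Heegner $\Q$-divisors on $\cD/\Gamma$ whose pull-backs to $\cD$ are $2\cH_6$ and $\cH_2$.

\subsection{Quasi-pullbacks}
For a positive definite sublattice $S\subset\Lambda$ put
\[
\cD(S)=\{[z]\in\cD\mid z\perp S\}.
\]
This is a connected submanifold of codimension ${\rm rk}(S)$. We write $\cD(S)^\bullet$ for the punctured affine cone over it. The linear forms $\langle z,s\rangle$, for $s$ in a basis of $S_\Q$, are part of a system of local coordinates on $\cD^\bullet$ at each point of $\cD(S)^\bullet$, because the tangent space there contains $S_\CC$. By a \emph{modular form of weight $\kappa$ on $\cD(S)$} we mean a holomorphic function on $\cD(S)^\bullet$ that is homogeneous of degree $-\kappa$ and invariant under some finite index subgroup of ${\rm O}(S^\perp)$ preserving $\cD(S)$.

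Let $S\subset S'$ be positive definite sublattices, and let $G\neq0$ be a modular form of weight $\kappa$ on $\cD(S)$ with multiplicity $\mu$ at a general point of $\cD(S')$. Choose a basis $s_1,\dots,s_c$ of the orthogonal complement of $S$ in $S'_\Q$, and let $I$ be the ideal sheaf of $\cD(S')^\bullet$. There are unique holomorphic functions $G_J$ on $\cD(S')^\bullet$ such that
\begin{equation}\label{eq:taylor}
G\equiv\sum_{|J|=\mu}G_J\cdot\langle z,s_1\rangle^{j_1}\cdots\langle z,s_c\rangle^{j_c}\pmod{I^{\mu+1}}.
\end{equation}
We call any non-zero $G_J$ a \emph{quasi-pullback} of $G$ to $\cD(S')$.

\begin{lemma}\label{lem:qp}
Let $G'$ be a quasi-pullback of $G$ to $\cD(S')$.
\begin{enumerate}
\item $G'$ is a modular form of weight $\kappa+\mu$.
\item For every $p\in\cD(S')$ one has $\mult_pG'\geq\mult_pG-\mu$.
\item Let $v\perp S'$ be a vector with $v^2>0$. If $G$ is divisible by $\langle z,v\rangle^\beta$, then so is $G'$.
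\end{enumerate}
\end{lemma}

\begin{proof}
A finite index subgroup of ${\rm O}(S'^\perp)$, extended by the identity on $S'$, fixes $G$ and the $s_i$. So (1) follows from the uniqueness in \eqref{eq:taylor} and from homogeneity. In local coordinates $G'$ is, up to a constant, the restriction of a partial derivative of $G$ of order $\mu$, which gives (2). For (3), the function $\langle z,v\rangle$ is not identically zero on $\cD(S')^\bullet$. Hence $G/\langle z,v\rangle^\beta$ also has multiplicity $\mu$ along $\cD(S')$, and we multiply its expansion \eqref{eq:taylor} by $\langle z,v\rangle^\beta$.
\end{proof}

\subsection{Shimura curves and CM points}\label{sec:shimura}
We recall some standard facts, for which we refer to \cite[Chapters III and IV]{Vig80} and \cite[Chapters 22, 23, 30 and 39]{Voight}.

Let $S\subset\Lambda$ be positive definite of rank $19$, so that $K=S^\perp$ has signature $(1,2)$. Assume that $\det K=2N$ with $N$ squarefree. The even Clifford algebra $\cO$ of $(K,x^2/2)$ is an order of reduced discriminant $N$ in an indefinite quaternion algebra over $\Q$. It is therefore an Eichler order, and $N=N^-N^+$, where $N^-$ is the discriminant of the algebra and $N^+$ is the level. The group $\Gamma_K=\cO^1/\{\pm1\}$ of units of norm one is a finite index subgroup of ${\rm O}(K)$. If $N^->1$, the Shimura curve $\cD(S)/\Gamma_K$ is compact, and its orbifold canonical bundle has degree
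\begin{equation}\label{eq:vol}
\vol(K)=\frac16\prod_{\ell\mid N^-}(\ell-1)\prod_{\ell\mid N^+}(\ell+1),
\end{equation}
where $\ell$ runs over primes.

Taking orthogonal complements identifies $\cD(S)$ with the set of positive lines in $K_\R$, on which the whole group ${\rm O}(K)$ acts. If $Z\subset\cD(S)$ is a finite union of orbits of a torsion-free finite index subgroup $\Gamma'\subset\Gamma_K$, we put
\[
\mass(Z)=\frac{|Z/\Gamma'|}{[\Gamma_K:\Gamma']}.
\]
This does not depend on $\Gamma'$. Taking $\Gamma'$ normal in ${\rm O}(K)$ shows that the mass is invariant under ${\rm O}(K)$.

For $x\in K^\vee$ with $x^2>0$, let $p_x\in\cD(S)$ be the point orthogonal to $x$. For $\Delta>0$ put
\[
Z_\Delta=\left\{p_x\ \middle|\ x\in K^\vee\text{ primitive},\ x^2=\frac{\Delta}{2N}\right\}.
\]
These sets are pairwise disjoint, and $p_x\in Z_\Delta$ exactly when the binary lattice $K\cap x^\perp$ has determinant $\Delta$. The map $y\wedge y'\mapsto yy'-y'y$ identifies $\bigwedge^2K\cong K^\vee(2N)$ with the lattice of elements of trace zero in $\Z+2\cO$, equipped with the reduced norm. So $Z_\Delta$ is the set of CM points given by optimal embeddings into $\cO$ of the quadratic order of discriminant $-\Delta$. For a discriminant $-\Delta<-4$, Eichler's formula reads
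\begin{equation}\label{eq:eichler}
\mass(Z_\Delta)=h(-\Delta)\prod_{\ell\mid N^-}\left(1-\left\{\frac{-\Delta}{\ell}\right\}\right)\prod_{\ell\mid N^+}\left(1+\left\{\frac{-\Delta}{\ell}\right\}\right).
\end{equation}
Here $h(-\Delta)$ is the class number of the order. The symbol in braces is $1$ if $\ell$ divides the conductor, and is the Kronecker symbol otherwise.

\begin{lemma}\label{lem:valence}
Assume $N^->1$. Let $f\neq0$ be a modular form of weight $\kappa$ on $\cD(S)$, and let $W_1,\dots,W_n$ be pairwise disjoint finite unions of orbits as above. If $\ord_pf\geq m_i$ for all $p\in W_i$, then
\[
\kappa\cdot\vol(K)\geq\sum_im_i\cdot\mass(W_i).
\]
\end{lemma}

\begin{proof}
On the conic in $\mathbb P(K_\CC)$, the tautological bundle is the cotangent bundle. For small enough $\Gamma'$, the form $f$ is thus a section of the $\kappa$-th power of the canonical bundle of the compact Riemann surface $\cD(S)/\Gamma'$. It has $\kappa\,[\Gamma_K:\Gamma']\vol(K)$ zeros, counted with multiplicity.
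\end{proof}

\section{Multiplicities along root strata}\label{sec:mult}

In this section and the next, $F$ is a form as in Theorem \ref{thm:forms}. For a root sublattice $S\subset\Lambda$ we write $\mu(S)=\mu_F(S)$ for the multiplicity of $F$ at a general point of $\cD(S)$. It depends only on the $\Gamma$-orbit of $S$.

Expand $F$ along $\cD(S)$ as in \eqref{eq:taylor}, and evaluate the coefficients at a general point of $\cD(S)^\bullet$. The result is a non-zero homogeneous polynomial $Q$ of degree $\mu(S)$ on $S_\CC$, the \emph{leading form} of $F$ along $\cD(S)$. For a root sublattice $S_0\subset S$, the submanifold $\cD(S_0)^\bullet$ is cut out by the coordinate functions $\langle z,s\rangle$ with $s\in S_0$. Hence
\begin{equation}\label{eq:lead}
Q\text{ has multiplicity at least }\mu(S_0)\text{ along the subspace of }S_\CC\text{ orthogonal to }S_0.
\end{equation}
The same bound holds along all translates of this subspace by the Weyl group of $S$, since that group is contained in $\Gamma$.

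We use the standard models $A_{n-1}=\langle e_i-e_j\rangle$ and $D_n=\langle e_i\pm e_j\rangle$ in $\Z^n$. Polynomials on $A_{n-1}\otimes\CC$ are the polynomials in $z_1,\dots,z_n$ that are invariant under simultaneous translation of the variables. The next lemma is the classical argument with rational normal curves through $n$ general points of $\mathbb P^{n-2}$.

\begin{lemma}\label{lem:A}
Let $S_0\subset S\subset\Lambda$ be of types $A_{n-2}$ and $A_{n-1}$, with $n\geq3$. Then
\[
(n-2)\,\mu(S)\geq n\,\mu(S_0).
\]
If equality holds, then the leading form $Q$ of $F$ along $\cD(S)$ satisfies
\begin{equation}\label{eq:inversion}
Q\left(\frac1{z_1},\dots,\frac1{z_n}\right)=\pm\frac{Q(z_1,\dots,z_n)}{(z_1\cdots z_n)^{\mu(S)-\mu(S_0)}}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\nu=\mu(S)-\mu(S_0)\geq0$. Choose distinct $z_1,\dots,z_n\in\CC$ with $Q(z)\neq0$, and consider
\[
g(t)=Q\left(\frac1{t-z_1},\dots,\frac1{t-z_n}\right).
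\]
Near $t=z_i$ we have $g(t)=(t-z_i)^{-\mu(S)}Q\big(e_i+O(t-z_i)\big)$. By \eqref{eq:lead}, $Q$ has multiplicity at least $\mu(S_0)$ at $e_i$, so $g$ has a pole of order at most $\nu$ at $z_i$. Therefore $g(t)\prod_i(t-z_i)^\nu$ is a polynomial.

Near $t=\infty$ we have $(t-z_i)^{-1}=t^{-1}+z_it^{-2}+O(t^{-3})$, and translation invariance gives
\[
g(t)=t^{-2\mu(S)}\big(Q(z)+O(t^{-1})\big).
\]
The polynomial thus has leading coefficient $Q(z)$ and degree $n\nu-2\mu(S)=(n-2)\mu(S)-n\mu(S_0)$. This proves the inequality. If equality holds, the polynomial is the constant $Q(z)$, and setting $t=0$ gives \eqref{eq:inversion}.
\end{proof}

\begin{lemma}\label{lem:D}
Let $S_0\subset S\subset\Lambda$ be of types $A_{18}$ and $D_{19}$. Then $\mu(S)\geq2\mu(S_0)$.
\end{lemma}

\begin{proof}
Since $19$ is odd, the Weyl group of $D_{19}$ acts transitively on the lines spanned by the vectors $(\pm1,\dots,\pm1)$. One of these lines is orthogonal to $S_0$. So the leading form $Q$ has multiplicity at least $\mu(S_0)$ at all these vectors. Taking the product over all $2^{19}$ choices of signs, write
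\[
\prod Q(\pm z_1,\dots,\pm z_{19})=\widetilde Q(z_1^2,\dots,z_{19}^2).
\]
The non-zero polynomial $\widetilde Q$ has degree $2^{18}\mu(S)$. Squaring the coordinates is a local isomorphism at $(1,\dots,1)$, so $\widetilde Q$ has multiplicity at least $2^{19}\mu(S_0)$ there. The multiplicity cannot exceed the degree.
\end{proof}

\begin{proposition}\label{prop:mult}
Let $R\subset S\subset\Lambda$ with $R$ of type $A_{18}$, and write $\mu(R)=171u$ with $u\in\Q_{\geq0}$. Then
\[
\mu(S)\geq\begin{cases}190u&\text{if }S\cong A_{19},\\ 342u&\text{if }S\cong D_{19},\\ 210u&\text{if }S\cong A_{20}.\end{cases}
\]
If $S\cong A_{20}$ and $\mu(S)=210u$, then $u$ is an integer and the leading form of $F$ along $\cD(S)$ is a constant multiple of $\prod_{i<j}(z_i-z_j)^u$.
\end{proposition}

\begin{proof}
The inequalities follow from Lemma \ref{lem:D} and from Lemma \ref{lem:A} with $n=20$ and $n=21$.

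Suppose $S\cong A_{20}$ and $\mu(S)=210u$. Then the sublattices $A_{19}\subset S$ have multiplicity exactly $190u$. As $171$, $190$ and $210$ have no common factor, $u$ is an integer. Identity \eqref{eq:inversion} holds with $n=21$ and exponent $20u$. Apply it to
\[
z=(\varepsilon y_1,\dots,\varepsilon y_{19},y_{20},y_{21}),\qquad y_i\in\CC^*.
\]
By \eqref{eq:lead} we have $Q(z)=O(\varepsilon^{171u})$, and hence
\[
Q\left(\frac1{y_1},\dots,\frac1{y_{19}},\frac\varepsilon{y_{20}},\frac\varepsilon{y_{21}}\right)
=\varepsilon^{210u}\,Q\left(\frac1{z_1},\dots,\frac1{z_{21}}\right)
=O\left(\varepsilon^{(210+171-380)u}\right)=O(\varepsilon^u).
\]
So $Q$ has multiplicity at least $u$ along $\{z_{20}=z_{21}=0\}$, and by translation invariance along the hyperplane $\{z_{20}=z_{21}\}$. The same argument applies to every pair of indices. Thus $Q$ is divisible by $\prod_{i<j}(z_i-z_j)^u$, and both have degree $210u$.
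\end{proof}

\section{Two Shimura curves}\label{sec:curves}

\subsection{The surface attached to $A_{18}$}
We write $\varpi_j$ for the fundamental weights of $A_n$. The group $A_n^\vee/A_n$ is cyclic of order $n+1$ with generator $\varpi_1$, the class of $\varpi_j$ is $j\varpi_1$, and $\varpi_j^2=j(n+1-j)/(n+1)$. If a root $\rho$ projects to $\varpi_1$ in $A_n\otimes\Q$, then $-\rho$ extends the Dynkin diagram at its first vertex, so $A_n+\Z\rho\cong A_{n+1}$. In the same way, a root that projects to $\varpi_2$ extends $A_n$ to $D_{n+1}$.

\begin{lemma}\label{lem:A20}
The lattice $\Lambda$ contains a sublattice $P\cong A_{20}$ with $\det P^\perp=7$.
\end{lemma}

\begin{proof}
Let $T$ be the lattice with Gram matrix $-\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right)$. The group $T^\vee/T$ has order $7$ and is generated by a vector $t$ with $t^2=-4/7$. The weight $\varpi_3$ of $A_{20}$ has order $7$ modulo $A_{20}$ and square $18/7$. Adjoining $\varpi_3+t$ to $A_{20}\oplus T$ gives an even lattice of signature $(20,2)$. Its discriminant group has order $3$ and is generated by $\varpi_7$, whose square is $14/3\equiv2/3\pmod 2$. By \cite[Corollary 1.13.3]{Nik79}, an indefinite even lattice of rank at least $3$ with cyclic discriminant group is determined by its signature and discriminant form. So this lattice is isomorphic to $\Lambda$.
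\end{proof}

We fix such a $P$ and a sublattice $R\subset P$ of type $A_{18}$. The \emph{strata} of the surface $\cD(R)$ are the subsets $\cD(S)$, where $R\subset S\subset\Lambda$ and $S$ has one of the types
\[
A_{18}\oplus A_1,\qquad A_{19},\qquad D_{19},\qquad A_{20}.
\]
The first three types give curves and the last gives points. None of these lattices has a proper even overlattice. Indeed, the determinants $38$ and $21$ are squarefree, and for $A_{19}$ and $D_{19}$ the element of order two in the discriminant group has odd square. So every such $S$ is primitive in $\Lambda$, and different lattices $S$ give different strata.

Write $\mu(R)=171u$, and fix a quasi-pullback $G$ of $F$ to $\cD(R)$. Its weight is
\begin{equation}\label{eq:w}
w=k+171u.
\end{equation}
Let $a,b,d,e$ be the smallest multiplicity of $G$ along a stratum of type $A_{18}\oplus A_1$, $A_{19}$, $D_{19}$, $A_{20}$, respectively. All four types occur: three of them inside $P$, and $D_{19}$ by the proof of Proposition \ref{prop:57} below. Lemma \ref{lem:qp}(2) and Proposition \ref{prop:mult} give
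\begin{equation}\label{eq:bde}
b\geq19u,\qquad d\geq171u,\qquad e\geq39u.
\end{equation}
A lattice $A_{20}\supset R$ can be written so that $R$ is supported on the first $19$ coordinates. Adjoining $e_{20}-e_{21}$, $e_1-e_{20}$ or $e_1-e_{21}$ to $R$ then gives one curve of type $A_{18}\oplus A_1$ and two curves of type $A_{19}$ through the corresponding point. Therefore
\begin{equation}\label{eq:eab}
e\geq a+2b.
\end{equation}
Finally, by Lemma \ref{lem:qp}(3), the form $G$ vanishes to order at least $\beta$ along the curve $\cD(R)\cap v^\perp$ for every short vector $v\perp R$.

\begin{lemma}\label{lem:glue}
Let $S\subset\Lambda$ be of type $A_{18}\oplus A_1$ or $A_{19}$, and let $K=S^\perp$.
\begin{enumerate}
\item For each $x\in K^\vee$ there is a unique class $\sigma(x)\in S^\vee/S$ such that $x+\varpi\in\Lambda^\vee$ for all $\varpi\in\sigma(x)$. For these $\varpi$ one has $x^2+\varpi^2\in\frac23\Z$. The map $\sigma\colon K^\vee/K\to S^\vee/S$ is a surjective homomorphism with kernel of order $3$.
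\item If $S\cong A_{18}\oplus A_1$, then $(N^-,N^+)=(57,1)$ and $\vol(K)=6$. If $S\cong A_{19}$, then $(N^-,N^+)=(15,2)$ and $\vol(K)=4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $S$ and $K$ are primitive, the projections of $\Lambda^\vee$ to $S^\vee$ and to $K^\vee$ are surjective. The kernel of the second is $\Lambda^\vee\cap S_\Q$. Modulo $S$, this is a subgroup of $S^\vee/S$ killed by $3$, hence trivial. This shows that $\sigma$ is well defined and surjective, and that $\Lambda^\vee/(S\oplus K)\cong K^\vee/K$. The group on the left has order $\sqrt{3\det S\det K}$, so $\det K=3\det S$. Together with \eqref{eq:norms}, this proves (1). It also gives $N=57$ and $N=30$ in the two cases.

By Witt's theorem, $K_\Q$ depends up to isometry only on the type of $S$, and so does the quaternion algebra. We may thus assume $S\subset P$. Then the point $\cD(P)$ lies in $Z_7$, so no factor in \eqref{eq:eichler} vanishes for $\Delta=7$. In $\Q(\sqrt{-7})$ the primes $3$, $5$, $19$ are inert and $2$ is split. Hence $3$, $5$, $19$ do not divide $N^+$, and $2$ does not divide $N^-$. The volumes follow from \eqref{eq:vol}.
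\end{proof}

\subsection{The curve of discriminant $57$}

\begin{proposition}\label{prop:57}
One has $3w+a\geq6\beta+4b+2d+2e$.
\end{proposition}

\begin{proof}
Choose $S=R\oplus\Z r$ of type $A_{18}\oplus A_1$ such that $G$ has order exactly $a$ along $\cD(S)$. Let $K=S^\perp$, and let $f$ be the quasi-pullback of $G$ to $\cD(S)$. It has weight $w+a$, and $\ord_pf\geq\mult_pG-a$ for all $p\in\cD(S)$. In particular, $\ord_pf$ is at least the sum of the orders of $G$ along the other curves of $\cD(R)$ through $p$.

The classes in $S^\vee/S$ are represented by $j\varpi_1+\epsilon r/2$, with $j\in\Z/19\Z$ and $\epsilon\in\{0,1\}$. The square $18j^2/19+\epsilon/2$, taken modulo $\frac23\Z$, determines $\epsilon$ and $\pm j$. Lemma \ref{lem:glue}(1) and \eqref{eq:norms} therefore give the following rule. If $y\in K^\vee$ and $\varpi\in S^\vee$ satisfy $y^2+\varpi^2=2$ (respectively $2/3$), then one of the vectors $\pm y+\varpi$ is a root (respectively a short vector).

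Let $x\in K^\vee$ be primitive with $x^2=\Delta/114$. We have $\varpi_1^2=18/19$, $\varpi_2^2=34/19$ and $(r/2)^2=1/2$. After possibly replacing $x$ by $-x$, the rule produces the vectors in the table below, all of which are orthogonal to $p_x$. The masses are given by \eqref{eq:eichler}.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|l|l|c}
\Delta&h(-\Delta)&\mass(Z_\Delta)&x^2&\text{roots}&\text{short vectors}&\ord_{p_x}f\geq\\ \hline
228&4&4&2&x&&a\\
120&4&8&20/19&x+\varpi_1&&b\\
76&3&6&2/3&&x&\beta\\
24&2&4&4/19&x+\varpi_2&&d\\
19&1&2&1/6&3x\pm\frac r2&2x,\ x\pm\frac r2&2a+3\beta\\
7&1&4&7/114&3x+\varpi_1+\frac r2&&e-a
\end{array}
\]

We justify the last column. For $\Delta=228$, $120$ and $24$, adjoining the listed root to $R$ gives another curve through $p_x$, of type $A_{18}\oplus A_1$, $A_{19}$ and $D_{19}$ respectively. For $\Delta=76$, the vector $x$ is short and orthogonal to $S$. For $\Delta=19$, the five listed vectors and $r$ are orthogonal to $R$ and pairwise non-proportional. They therefore cut out five further curves through $p_x$, two of type $A_{18}\oplus A_1$ and three contained in $\cH_2$. For $\Delta=7$, the negative of the listed root joins the Dynkin diagrams of $R$ and $\Z r$ into a chain, so $p_x$ is a stratum of type $A_{20}$.

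Lemma \ref{lem:valence} now gives
\[
6(w+a)\geq4a+8b+6\beta+4d+2(2a+3\beta)+4(e-a),
\]
which is the assertion.
\end{proof}

\subsection{The curve of discriminant $15$ and level $2$}

\begin{proposition}\label{prop:30}
One has $w+b\geq\beta+a+d+e$.
\end{proposition}

\begin{proof}
Choose $S\supset R$ of type $A_{19}$ such that $G$ has order exactly $b$ along $\cD(S)$. Let $K=S^\perp$, and let $f$ be the quasi-pullback of $G$ to $\cD(S)$. It has weight $w+b$, and $\ord_pf\geq\mult_pG-b$. In this proof the $\varpi_j$ are the weights of $S$, so $\varpi_1^2=19/20$ and $\varpi_2^2=9/5$.

For $y\in K^\vee$ write $\sigma(y)=j\varpi_1$ with $j\in\Z/20\Z$. The condition $y^2+19j^2/20\in\frac23\Z$ determines $j^2$ modulo $40$. It gives
\begin{equation}\label{eq:j}
j=0\ \text{ if }y^2\in\left\{2,\tfrac23\right\},\qquad j=\pm2\ \text{ if }y^2=\tfrac15,\qquad j\in\{\pm1,\pm9\}\ \text{ if }y^2=\tfrac{21}{20}.
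\end{equation}

Let $x\in K^\vee$ be primitive with $x^2=\Delta/60$. If $\Delta=7$, then $(3x)^2=21/20$. Thus $Z_7$ is the disjoint union of the set $Z_7'$ where $\sigma(3x)=\pm\varpi_1$ and the set $Z_7''$ where $\sigma(3x)=\pm9\varpi_1$. Both sets are stable under the isometries acting trivially on $K^\vee/K\cong\Z/60\Z$. Multiplication by $49$ preserves the discriminant form, since $49^2\equiv1\pmod{120}$. For an indefinite even lattice of rank at least $3$ with cyclic discriminant group, every isometry of the discriminant form lifts to the lattice \cite[Theorem 1.14.2]{Nik79}. As $49\equiv9\pmod{20}$, such a lift exchanges $Z_7'$ and $Z_7''$. By \eqref{eq:eichler} we have $\mass(Z_7)=8$, so $\mass(Z_7')=4$.

After possibly replacing $x$ by $-x$, we obtain the following table from \eqref{eq:eichler}, \eqref{eq:j} and \eqref{eq:norms}.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|l|l|c}
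\text{set}&h(-\Delta)&\mass&x^2&\text{roots}&\text{short vectors}&\ord_{p_x}f\geq\\ \hline
Z_{120}&4&4&2&x&&a\\
Z_{40}&2&4&2/3&&x&\beta\\
Z_{12}&1&4&1/5&x+\varpi_2&&b+d\\
Z_7'&1&4&7/60&3x+\varpi_1&&e-b
\end{array}
\]
Here the order of discriminant $-12$ has conductor $2$, so the primes $2$, $3$, $5$ contribute the factors $2$, $1$, $2$ to $\mass(Z_{12})$.

In the first two rows, $x$ cuts out a second curve of $\cD(R)$ through $p_x$. It has type $A_{18}\oplus A_1$ in the first row and lies in $\cH_2$ in the second. In the third row, the listed root extends $S$ to a lattice $D_{20}$. Choose coordinates on it with $S=\langle e_i-e_j\rangle$ and with $R$ supported on the first $19$ coordinates. Then $R+\Z(e_1+e_{20})\cong A_{19}$ and $R+\Z(e_1+e_2)\cong D_{19}$ give two further curves through $p_x$. In the last row, the listed root extends $S$ to $A_{20}$. This justifies the last column.

Lemma \ref{lem:valence} gives $4(w+b)\geq4a+4\beta+4(b+d)+4(e-b)$, as required.
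\end{proof}

\begin{remark}
The form $\Phi$ gives an independent check of both tables. Counting hyperplanes in its divisor, one finds $u=1$ and
\[
(w,\beta,a,b,d,e)=(219,27,1,19,171,39).
\]
Both sides of Proposition \ref{prop:57} then equal $658$, and both sides of Proposition \ref{prop:30} equal $238$. So the listed points account for all zeros of the quasi-pullbacks of $\Phi$.
\end{remark}

\section{The slope and the effective cone}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Adding Propositions \ref{prop:57} and \ref{prop:30} and using \eqref{eq:bde}, we get
\begin{equation}\label{eq:first}
4w\geq7\beta+3(b+d+e)\geq7\beta+687u.
\end{equation}
Combining Proposition \ref{prop:57} with \eqref{eq:eab} and \eqref{eq:bde}, we get
\begin{equation}\label{eq:second}
3w\geq6\beta+6b+2d+e\geq6\beta+495u.
\end{equation}
By \eqref{eq:w}, these are the inequalities $4k\geq7\beta+3u$ and $k+6u\geq2\beta$ of \eqref{eq:two}. Twice the first plus the second is $9k\geq16\beta$.

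Call a non-zero form \emph{extremal} if it satisfies the hypotheses of the theorem with $9k=16\beta$. If $F$ is extremal, then \eqref{eq:first} and \eqref{eq:second} are chains of equalities. Hence $k=48u$, $\beta=27u$ and $e=39u$. The last equality and Lemma \ref{lem:qp}(2) show that some $S\supset R$ of type $A_{20}$ has $\mu_F(S)\leq210u$.

Sublattices of $\Lambda$ of a given isometry type form finitely many $\Gamma$-orbits. Choose lattices $S_1,\dots,S_n\supset R$ of type $A_{20}$ such that every lattice of this type containing $R$ is $\Gamma$-equivalent to one of them. Using Proposition \ref{prop:mult}, we have shown:
\begin{itemize}
\item[$(*)$] An extremal form $F$ has weight $48u$ for an integer $u\geq0$. It satisfies $\mu_F(S_i)\geq210u$ for all $i$, with equality for at least one $i$. Whenever equality holds, its leading form along $\cD(S_i)$ is proportional to the $u$-th power of the product of the positive roots of $S_i$.
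\end{itemize}

The lattice $S_i$ is primitive, and $S_i^\vee$ has minimum $20/21>2/3$. So the point $\cD(S_i)$ lies on exactly $210$ hyperplanes of $\cH_6$ and on none of $\cH_2$. The leading form of $\Phi$ there is thus a non-zero multiple of the product of the positive roots.

Let $F$ be extremal of weight $48u$. It suffices to prove the claim for a power of $F$, so we may assume that $F$ and $\Phi^u$ have trivial character. By $(*)$ there are constants $c_i$ such that $F-c_i\Phi^u$ has multiplicity greater than $210u$ at the point $\cD(S_i)$. The product
\[
\prod_{i=1}^n\left(F-c_i\Phi^u\right)
\]
has weight $48nu$ and vanishes to order at least $27nu$ along $\cH_2$. It has multiplicity greater than $210nu$ at every $\cD(S_i)$. If it were non-zero, it would be an extremal form violating $(*)$. Hence $F=c_i\Phi^u$ for some $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
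Let $E$ be an effective divisor on $\cM$ whose closure $\overline E$ has class $\alpha\lambda-\beta\cC_2$ with $\alpha,\beta>0$. For sufficiently divisible $m$, the divisor $m(\overline E+\beta\cC_2)$ is cut out by a section of $\lambda^{\otimes m\alpha}$. This section is a modular form $F$ of weight $m\alpha$ that vanishes to order $m\beta$ along $\cH_2$. Theorem \ref{thm:forms} gives $s(E)=\alpha/\beta\geq16/9$. In case of equality, $F$ is proportional to a power of $\Phi$, so $E$ is supported on the irreducible divisor $\cC_6\cap\cM$. By \eqref{eq:C6}, this divisor has slope $16/9$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cone}]
Let $E$ be a prime divisor on $\cD/\Gamma$ that meets $\cM$, with class $\alpha\lambda-\beta\cC_2$. The complement of $\cM$ in its GIT compactification has codimension at least two \cite{Laz09}, and $\lambda|_\cM$ extends to an ample class there \cite[Theorem 4.1]{Loo09}. Hence $\alpha>0$. By \eqref{eq:C6},
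\[
E=\frac{\alpha}{96}\,\cC_6+\left(\frac{9\alpha}{16}-\beta\right)\cC_2
\]
in ${\rm Pic}_\Q(\cD/\Gamma)$. The second coefficient is non-negative: this is clear if $\beta\leq0$, and it is Theorem \ref{thm:slope} if $\beta>0$. So every effective class lies in the closed cone spanned by $\cC_2$ and $\cC_6$.

Finally, let $\varphi\neq0$ be a regular function on $(\cD/\Gamma)\setminus\cC_6$. For large $m$, the product $\varphi\,\Phi^m$ is a holomorphic modular form of weight $48m$ that vanishes to order at least $27m$ along $\cH_2$. By the equality case of Theorem \ref{thm:forms}, the function $\varphi$ is constant.
\end{proof}

\end{document}
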